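\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hF}{\hat{\mathcal{F}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FZ}{\mathrm{FZ}}
\DeclareMathOperator{\res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\begin{document}

\title{Integrable Deformations of the Riemann Hierarchy\\ and the Tautological Ring of $\mathcal M_g$}
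\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the infinitesimal tau-symmetric deformations of the Riemann hierarchy. Those of order $\ve^{2g}$ form the dual space of the ring of kappa classes of $\M_g$ modulo the Faber-Zagier relations. We then solve the integrability conditions for deformations of fixed degree and large order. It follows that for every $k$ and all sufficiently large $g$ the tautological group $R^{g-2-k}(\M_g)$ has dimension $p(k)$, has no relations besides those of Faber and Zagier, and is dual to $R^k(\M_g)$. This proves Faber's perfect pairing conjecture and the completeness of the Faber-Zagier relations at any fixed distance from the top degree, in large genus. We also show that the Faber-Zagier relations are equivalent to the identity $\Theta^{g+1}=0$ on the universal Jacobian.
\vskip 0.3true cm
\noindent {\bf Keywords}\ \ Riemann hierarchy; integrable deformation; tautological ring; Faber's conjecture; Faber-Zagier relations
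\end{abstract}

\tableofcontents

\section{Introduction}

Dubrovin and Zhang proposed in \cite{DZ} to recover higher genus Gromov-Witten theory by classifying the integrable deformations of a dispersionless hierarchy. Semisimple bihamiltonian deformations are classified by their central invariants \cite{DLZ, LZ05}. By computing these invariants, Li, Liu, Qu and Zhang \cite{LLQZ} gave evidence for Brini's conjecture \cite{Br} on the Ablowitz-Ladik hierarchy and local $\mathbb{CP}^1$. Behind this approach is the expectation that integrability by itself encodes the intersection theory of the moduli spaces of curves. The basic test case is the Riemann hierarchy
\[
\frac{\p u}{\p t_p}=\frac{u^p}{p!}\,u_x,\qquad p\ge 0 .
\]
Dubrovin, Liu, Yang and Zhang \cite{DLYZ} conjectured that its tau-symmetric deformations are given by Hodge integrals. This conjecture was studied by Buryak and Rossi \cite{BR}, and was proved by Hern\'andez Iglesias \cite{HI} for deformations in which the term $\ve^2u_{xxx}$ has a nonzero coefficient. In this paper we show that the linearized integrability conditions of the Riemann hierarchy coincide with the known relations in the tautological ring of $\M_g$. We then use this identification to prove a new theorem about that ring.

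The tautological ring $R^*(\M_g)$ is the subring of the rational Chow ring of $\M_g$ generated by $\kappa_1,\kappa_2,\dots$. By the theorems of Looijenga \cite{Lo} and Faber \cite{Fa}, it vanishes in degrees above $g-2$ and $R^{g-2}(\M_g)\cong\mathbb Q$. Two conjectures have guided its study. Faber \cite{Fa} conjectured that the pairings
\begin{equation}\label{pairing}
R^k(\M_g)\times R^{g-2-k}(\M_g)\to R^{g-2}(\M_g)
\end{equation}
are perfect. The second conjecture, which is the case of $\M_g$ in Pixton's conjecture \cite{PPZ15}, states that all relations among the kappa classes are spanned by the Faber-Zagier relations, whose validity was proved in \cite{PP}. Both conjectures hold for $g\le 23$. Pixton has recently shown that the first one fails for $g=25$ \cite{Pi}.

For large $g$ the ring is known in low degrees. If $k\le g/3$, then $R^k(\M_g)$ has dimension $p(k)$, the number of partitions of $k$ \cite{Bo, MW}. Near the top degree much less is known. The bound of Pandharipande, Pixton and Zvonkine \cite{PPZ19} for the dimension in degree $g-2-k$ is the number of partitions of $g-2-k$ into at most $k+1$ parts, which grows like $g^k$. As far as we know, even $\dim R^{g-3}(\M_g)$ has been determined for only finitely many $g$.

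Let $R^d_{\FZ}(g)$ be the space of polynomials of degree $d$ in the kappa classes modulo the Faber-Zagier relations. Let $\HH^{n,m}$ be the space of infinitesimal tau-symmetric deformations of the Riemann hierarchy, modulo the trivial ones, in which the Hamiltonian $\int u^3/6\,dx$ receives a correction with $n$ factors and $m\ge3$ derivatives. We prove the following results.
\begin{enumerate}
\item The space $\HH^{n,m}$ vanishes for odd $m$, and $\HH^{n,2g}$ is dual to $R^{g-n}_{\FZ}(g)$ (Theorem \ref{thm-iso}).
\item The Faber-Zagier relations span the same space as the relations obtained by pushing forward the identity $\Theta^{g+1}=0$ (Theorem \ref{thm-equiv}).
\item For every $k\ge0$ and all $g\ge g_0(k)$ we have
\[
\dim R^{g-2-k}(\M_g)=p(k).
\]
The Faber-Zagier relations are complete in this degree, and the pairing \eqref{pairing} is perfect (Theorem \ref{thm-main}).
\end{enumerate}
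The third statement is the main result. Its proof does not give an explicit value of $g_0(k)$.

Several ideas that we use come from earlier work. The representation of a deformation by a functional with poles in $u_x$ is the quasi-triviality of \cite{Du, LZ06}. The relation between kappa classes and Laplace transforms at a critical point appears in \cite{Ey}. The origin of the Faber-Zagier relations in the cancellation of poles at an $A_2$ singularity was found in \cite{PPZ15} and developed by Janda \cite{Ja}. Relations obtained from the Jacobian were studied by Randal-Williams \cite{RW} and Yin \cite{Yin}, and Clader and Janda \cite{CJ} deduced them from Pixton's relations. We have not found the converse implication in the literature. Our filtration of functionals by diagonals is modelled on the Cousin complexes of \cite{BD}.

The paper has the following plan. In Sec.\,2 we describe infinitesimal deformations by their residues at a critical point of $u$. In Sec.\,3 we identify these residues with the solutions of the Faber-Zagier relations. In Sec.\,4 we introduce multilocal functionals, and in Sec.\,5 we use them to bound $\dim\HH^{n,m}$ for large $m$. In Sec.\,6 we prove the main theorem, and Sec.\,7 contains concluding remarks. All vector spaces are taken over $\C$.

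\section{Infinitesimal deformations of the Riemann hierarchy}

Let $\A=\C[u,u_1,u_2,\dots]$, where $u_0=u$ and $u_s$ stands for $\p_x^su$, and let $\p$ be the total derivative. A monomial $\prod u_s^{a_s}$, possibly with negative exponents, has \emph{degree} $n=\sum a_s$ and \emph{order} $m=\sum sa_s$. We say that it has \emph{type} $(n,m)$. The space of local functionals is
\[
\F=\A/(\p\A+\C)=\bigoplus_{n\ge1,\,m\ge0}\F^{n,m}.
\]

For a polynomial $f\in\C[v]$, let $X_f$ be the derivation that commutes with $\p$ and satisfies $X_f(u)=f(u)u_1$. In particular $X_1=\p$, and $X_v$ is the flow $u_t=uu_x$. The $X_f$ commute with each other, and $[\p/\p u,X_f]=X_{f'}$. We can write
\begin{equation}\label{XL}
X_f=f(u)\p+\sum_{j\ge1}f^{(j)}(u)L_j,
\end{equation}
where $L_j$ is a derivation of $\C[u_1,u_2,\dots]$ that raises the order by one and kills $u_s$ for $s<j$. For $\gamma\in\C[u_2^{\pm1},u_3,\dots]$ of type $(n,m)$ the Leibniz rule gives
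\begin{equation}\label{L1}
L_1(u_1^j\gamma)=(n+m+j)\,u_1^{j+1}\gamma+u_1^j\Lambda\gamma .
\end{equation}
Here $\Lambda$ is the locally nilpotent derivation defined by $\Lambda u_s=\sum_{i=2}^{s-1}\binom si u_iu_{s+1-i}$.

With respect to the Hamiltonian operator $\p$, the flow $X_f$ has the Hamiltonian $H_f=\int\theta(u)dx$, where $\theta''=f$. We look for corrections $H_f+\ve^mh_f$ that are in involution to first order. For the operator $\p$, tau-symmetry is equivalent to the condition that $\p/\p u$ maps each Hamiltonian to the preceding one \cite[Sec.\,3.1]{BR}. This leads to the following definition.

\begin{defn}
An \emph{infinitesimal deformation} of type $(n,m)$, $m\ge3$, is a linear map $f\mapsto h_f\in\F$ with $h_1=0$ and $h_{v^p}\in\F^{n+p-1,m}$ such that
\begin{equation}\label{cocycle}
X_fh_\chi=X_\chi h_f,\qquad \frac{\p h_f}{\p u}=h_{f'}\qquad\text{for all } f,\chi\in\C[v].
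\end{equation}
It is \emph{trivial} if $h_f=X_fF$ for some $F\in\F$, that is, if it is produced by a canonical Miura-type transformation. We denote the quotient by the trivial deformations by $\HH^{n,m}$.
\end{defn}

We will use functionals with densities in $\A[u_1^{-1}]$. They form a space $\F_{\rm loc}$ that contains $\F$.

\begin{lem}\label{lem-bij}
For $m\ge2$, the flow $X_v$ maps the part of $\F_{\rm loc}$ of order $m$ bijectively onto the part of order $m+1$.
\end{lem}
\begin{proof}
Take $u$ as the independent variable and put $q=dx/du$. A density $\rho\,dx$ of order $m$ becomes $\tilde\rho\,du$, where $\tilde\rho\in\C[u,q^{\pm1},q',q'',\dots]$ is homogeneous of degree $1-m$ in $q,q',\dots$. For $m\ge2$ every monomial of $\tilde\rho$ contains a negative power of $q$. The flow $X_v$ becomes $-\p/\p q$. This operator is bijective from degree $1-m$ to degree $-m$, and it commutes with $d/du$.
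\end{proof}

Let $s=1$ or $2$ and $\rho\in\A[u_s^{-1}]$. If $u(x)$ is a germ for which $u_s$ has a simple zero at $x=0$, we put $\res_s\rho=\res_{x=0}\rho\,dx$. This is an element of $\A[u_{s+1}^{-1}]/(u_s)$, and it vanishes on $\A$ and on total derivatives.

\begin{lem}\label{lem-poles}
If $\res_s\rho=0$, then $\rho\in\A+\p\A[u_s^{-1}]$. The same is true with $\A$ replaced by $\C[u_s,u_{s+1},\dots]$.
\end{lem}
\begin{proof}
After inverting $u_{s+1}$ we can integrate by parts until the pole in $u_s$ is simple. It then disappears, because the residue is zero. So $\rho-\p\gamma\in\A[u_{s+1}^{-1}]$, where $\gamma$ is a combination of monomials with negative powers of $u_s$. Let $\gamma^-$ be the part of $\gamma$ that also has negative powers of $u_{s+1}$. Then $\p\gamma^-$ contains no monomial with negative powers of both variables. If $\gamma^-\neq0$ and $u_t$ is the highest variable occurring in it, the term $u_{t+1}\p\gamma^-/\p u_t$ of $\p\gamma^-$ consists of such monomials and cannot cancel. Hence $\gamma^-=0$, and $\rho-\p\gamma$ has no poles in $u_s$ or $u_{s+1}$.
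\end{proof}

We regard elements of $\C[u_2^{\pm1},u_3,\dots]$ as functions of a germ $u(x)$ at a nondegenerate critical point. The flow $X_f$ acts on such germs by the shear $x\mapsto x-tf(u)$. We call a function invariant under all these flows a \emph{shear invariant}. Let $u_c$ be the critical value, and write
\[
u=u_c+\frac{\zeta^2}2,\qquad x=c_0+c_1\zeta+c_2\zeta^2+\dots,\qquad c_1=u_2^{-1/2}.
\]
The shears translate the coefficients $c_{2j}$ arbitrarily and fix the $c_{2j+1}$. The latter are encoded in the formal Gaussian integral
\begin{equation}\label{Psi}
\Psi(z)=\frac1{\sqrt{2\pi z}}\int e^{-(u-u_c)/z}dx=\sum_{j\ge0}(2j+1)!!\,c_{2j+1}z^j=u_2^{-1/2}\exp\sum_{j\ge1}\ell_jz^j .
\end{equation}
Therefore the ring of shear invariants is $\C[u_2^{\pm1},\ell_1,\ell_2,\dots]$. The generator $\ell_j$ has type $(-j,0)$. For instance,
\begin{equation}\label{l12}
\ell_1=\frac{5u_3^2}{24u_2^3}-\frac{u_4}{8u_2^2},\qquad \ell_2=\frac{5u_3^4}{16u_2^6}+O(u_2^{-5}).
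\end{equation}

\begin{prop}\label{prop-res}
Every infinitesimal deformation of type $(n,m)$ has the form $h_f=X_fF$ with a unique $F\in\F_{\rm loc}$ of order $m-1$. The residue $\res_1F$ is a shear invariant of type $(n-1,m-2)$, and it vanishes if and only if the deformation is trivial. Conversely, let $F\in\C[u_1^{\pm1},u_2,\dots]$ have type $(n-1,m-1)$ and a shear invariant residue. Then $h_f=X_f\int F\,dx$ is an infinitesimal deformation.
\end{prop}
\begin{proof}
By Lemma \ref{lem-bij} there is a unique $F$ with $X_vF=h_v$. By \eqref{cocycle}, $X_v$ annihilates $h_f-X_fF$ and $\p F/\p u$, so both vanish. The derivative of $\res_1F$ along the flow $X_f$ is $\res_1X_fF$. By Lemma \ref{lem-poles} it vanishes exactly when $X_fF\in\F$. By the same lemma, $\res_1F=0$ exactly when $F\in\F$.
\end{proof}

It remains to decide which shear invariants occur as residues.

\section{Relation with the Faber-Zagier relations}

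Fix $g\ge2$, and put $\kappa_0=2g-2$ and $\kappa_{-1}=0$. Let $\C[\kappa]_d$ be the space of polynomials of degree $d$ in $\kappa_1,\kappa_2,\dots$, where $\deg\kappa_j=j$. For a series $\Psi=\exp\sum_{j\ge0}\ell_jz^j$ we define
\[
\mathcal E_d(\Psi)=\Bigl[\exp\Bigl(-\sum_{j\ge0}\ell_j\kappa_j\Bigr)\Bigr]_d\in\C[\kappa]_d .
\]
Let
\[
A(z)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}z^i,\qquad B(z)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\frac{6i+1}{6i-1}z^i .
\]
Define $\FZ_{d,\sigma}$, for partitions $\sigma$ with no part congruent to $2$ modulo $3$, by
\[
\mathcal E_d\Bigl((1+zp_3+z^2p_6+\cdots)A(z)+(p_1+zp_4+z^2p_7+\cdots)B(z)\Bigr)=\sum_\sigma \FZ_{d,\sigma}\,p^\sigma .
\]
The \emph{Faber-Zagier relations} \cite{PP} are the $\FZ_{d,\sigma}$ for which $g-1+|\sigma|-3d$ is negative and even. We write $R^d_{\FZ}(g)$ for the quotient of $\C[\kappa]_d$ by their span, and set $R^d_{\FZ}(g)=0$ for $d<0$.

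To a linear form $\varphi$ on $\C[\kappa]_d$ we attach the shear invariant
\[
r_\varphi=\varphi\bigl(\mathcal E_d(\Psi)\bigr),
\]
where $\Psi$ is the series \eqref{Psi}. It is $u_2^{g-1}$ times a polynomial of weighted degree $d$ in the $\ell_j$. Hence $\varphi\mapsto r_\varphi$ is a bijection onto the shear invariants of type $(g-1-d,\,2g-2)$.

By a \emph{cusp family} we mean a family of functions $u(x)$ given parametrically by
\[
u=\frac{\zeta^3}{3}-b^2\zeta+c(b^2),\qquad x=x(\zeta,b^2),
\]
where $c$ and $x$ are holomorphic near the origin and $\p_\zeta x(0,0)\ne0$. We write $r(\pm b)$ for the values of a shear invariant $r$ at the critical points $\zeta=\pm b$.

\begin{lem}\label{lem-cusp}
The form $\varphi$ annihilates the Faber-Zagier relations of degree $d$ if and only if $r_\varphi(b)+r_\varphi(-b)$ is holomorphic at $b=0$ for every cusp family.
\end{lem}
\begin{proof}
The value $r_\varphi(\pm b)$ depends on a finite jet of $x$. By Weierstrass division by a power of $\zeta^2-b^2$, we may assume that $\p_\zeta x$ is a polynomial in $\zeta$. Under the integral \eqref{Psi} we have $\zeta^{j+2}d\zeta\equiv(b^2\zeta^j+jz\zeta^{j-1})d\zeta$. Thus
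\[
dx\equiv(Q_0(z)+Q_1(z)\zeta)\,d\zeta,\qquad Q_0=\sum a_{3i}z^i,\quad Q_1=\sum a_{3i+1}z^i,
\]
where the $a_j$ are holomorphic in $b^2$ and $a_0\ne0$ at $b=0$. The reduction is triangular on the monomials $\zeta^j$ with $j\not\equiv2$ modulo $3$. So any constant polynomials $Q_0,Q_1$ with $a_0\neq0$ occur.

Put $t=z/(576b^3)$. At $\zeta=b$ the Gaussian expansion of the integral of $d\zeta$ is $(2b)^{-1/2}A(t)$. Differentiation with respect to $b^2$ shows that the integral of $\zeta\,d\zeta$ is
\[
(2b)^{-1/2}\,b\,\bigl(A-144tA-864t^2A'\bigr)=-(2b)^{-1/2}\,b\,B(t).
\]
Hence $\Psi=(2b)^{-1/2}\bigl(Q_0A(t)-bQ_1B(t)\bigr)$. Substituting $p_j=\pm576^{[j/3]}b^ja_j/a_0$ in the definition of $\FZ_{d,\sigma}$, we obtain the Laurent expansion
\[
r_\varphi(b)=a_0^{2-2g}\sum_\sigma C_\sigma\,b^{\,g-1+|\sigma|-3d}\,(a/a_0)^\sigma\,\varphi(\FZ_{d,\sigma})
\]
with nonzero constants $C_\sigma$. The sum $r_\varphi(b)+r_\varphi(-b)$ retains the even powers of $b$, and the assertion follows.
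\end{proof}

We next recall a second family of relations. Let $\pi:\mathcal C_g^N\to\M_g$ be the $N$-th fibre power of the universal curve. Denote its cotangent classes by $\omega_i$ and its diagonals by $D_{ij}$. For integers $\xi_i$ with sum zero, the class
\[
\Theta=\frac12\sum_i\xi_i^2\omega_i-\sum_{i<j}\xi_i\xi_jD_{ij}
\]
is a pullback of the theta divisor of the universal Jacobian. It satisfies $\Theta^{g+1}=0$ in the rational Chow ring \cite{DM, GZ, Ha}. The usual rules
\[
D_{ij}^2=-\omega_iD_{ij},\qquad \omega_iD_{ij}=\omega_jD_{ij},\qquad D_{ij}D_{jk}=D_{ij}D_{ik},\qquad \pi_*\omega^{j+1}=\kappa_j
\]
express $\pi_*\Theta^{d+N}$ as an element of $\C[\kappa]_d$. For $d+N>g$ we call these elements the \emph{theta relations}.

\begin{thm}\label{thm-equiv}
Let $0\le d\le 3g-3$, and let $\varphi$ be a linear form on $\C[\kappa]_d$. The following conditions are equivalent:
\begin{enumerate}
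\item[(a)] $\varphi$ annihilates the Faber-Zagier relations;
\item[(b)] the functional $\int u_2r_\varphi\,dx$ has a polynomial density;
\item[(c)] $r_\varphi=\res_1F$ for some $F\in\A[u_1^{-1}]$;
\item[(d)] $\varphi$ annihilates the theta relations.
\end{enumerate}
\end{thm}
\begin{proof}
Write $r=r_\varphi$ and $n=g-d$. By Lemma \ref{lem-poles}, condition (b) is equivalent to $\res_2(u_2r)=0$.

(c)$\Rightarrow$(a). In a cusp family $r(b)+r(-b)$ is the integral of $F\,dx/2\pi i$ over a fixed small circle around $\zeta=0$. It is therefore holomorphic at $b=0$, and Lemma \ref{lem-cusp} applies.

(a)$\Rightarrow$(b). Let $u(x)$ be a polynomial with $u_2(0)=0$ and $u_3(0)\ne0$. Since $r$ does not involve $u$ and $u_1$, we may assume $u_1(0)=0$. Then
\[
\res_2(u_2r)=\res_{x=0}r\,du_1=\res_{\beta=0}T(\beta)\,d\beta,
\]
where $T(\beta)$ is the sum of the values of $r$ at the two critical points of $u-\beta x$ near $x=0$. By the normal form of \cite{CFU}, the functions $u-\beta x$ form a cusp family in which $b^2$ is a local coordinate at $\beta=0$. So $T$ is holomorphic by Lemma \ref{lem-cusp}.

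(b)$\Rightarrow$(c). By Lemma \ref{lem-poles} we have $u_2r=h+\p G$, where $h\in\C[u_2,u_3,\dots]$ has type $(n,2g)$ and $G\in\C[u_2^{\pm1},u_3,\dots]$ has type $(n,2g-1)$. Put $\mu=n+2g-2$, which is positive because $d\le3g-3$. We solve the equations
\[
(L_1-u_1)F=h,\qquad L_1\tilde G=G
\]
by series of the form $\sum_{j\ge1}u_1^{-j}\gamma_j$. By \eqref{L1}, in both cases $\mu\gamma_1$ equals the right hand side and $(\mu+j-1)\gamma_j=-\Lambda\gamma_{j-1}$. The series terminate, and $F\in\C[u_1^{\pm1},u_2,\dots]$.

Shear invariance gives $\Lambda r=0$, so $(L_1-u_1)(u_2r/u_1)=\mu u_2r$. Moreover $(L_1-u_1)\p=\p L_1$. It follows that $L_1-u_1$ annihilates
\[
F+\p\tilde G-\frac{u_2r}{\mu u_1}.
\]
This expression contains only negative powers of $u_1$, so it vanishes by the same recursion. Thus $\res_1(\mu F)=r$. We also record that
\begin{equation}\label{hv}
X_v\int F\,dx=\int(L_1-u_1)F\,dx=\int u_2r\,dx .
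\end{equation}

(b)$\Leftrightarrow$(d). Take $u=x^2/2+\sum_{i=1}^N\epsilon_ie^{\xi_ix}$ with $\epsilon_i^2=0$ and $\sum\xi_i=0$. For $S\subset\{1,\dots,N\}$ put $\epsilon_S=\prod_{i\in S}\epsilon_i$ and $\xi_S=\sum_{i\in S}\xi_i$. The Gaussian integral equals
\[
e^{-u_c/z}\Psi=\sum_S(-z)^{-|S|}\epsilon_S\,e^{z\xi_S^2/2}.
\]
Its logarithm is a sum over connected graphs $\Gamma$ with nonempty vertex set $S$:
\[
-\frac{u_c}{z}+\log\Psi=\sum_{S,\Gamma}(-z)^{-|S|}\epsilon_S\prod_{i\in S}e^{z\xi_i^2/2}\prod_{\{i,j\}\in\Gamma}\bigl(e^{z\xi_i\xi_j}-1\bigr).
\]
On the other hand,
\[
e^{\Theta}=\prod_ie^{\omega_i\xi_i^2/2}\prod_{i<j}\Bigl(1-D_{ij}\frac{e^{\omega_i\xi_i\xi_j}-1}{\omega_i}\Bigr).
\]
Expand this product as a sum over graphs and push it forward. A connected component $\Gamma$ on $S$ contributes minus the corresponding term of the logarithm, with $z^j$ replaced by $\kappa_j$. Hence the coefficient of $\epsilon_1\cdots\epsilon_N$ in $r$ is
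\begin{equation}\label{theta}
\varphi(\pi_*\Theta^{d+N})/(d+N)!\,.
\end{equation}

Now $u_2r\,dx=r\,d\beta$ with $\beta=u_1$. Passing from $u$ to $u-\beta x$ replaces $\epsilon_i$ by $\epsilon_ie^{\xi_i\beta}$, which leaves \eqref{theta} unchanged. So \eqref{theta} is the $N$-th Taylor coefficient of $H=\int u_2r\,dx$ at the point $x^2/2$, evaluated on the functions $e^{\xi_ix}$. Condition (d) says that these coefficients vanish for $N>n$. This holds if $H$ is polynomial, since $H$ has degree $n$.

Conversely, suppose that they vanish. Then the Laurent polynomial $\delta H/\delta u$ has a finite Taylor expansion at $u_2=1$, so it is a polynomial. The variation of $\res_2(u_2r)$ is the residue of $\delta u\cdot\delta H/\delta u$, which is zero. Thus $\res_2(u_2r)$ is a constant. It has order $2g-1>0$, so it vanishes.
\end{proof}

Since $\dim\M_g=3g-3$, the implication (d)$\Rightarrow$(a) gives a new proof that the Faber-Zagier relations hold in $R^*(\M_g)$. Together with Proposition \ref{prop-res}, the theorem also describes all infinitesimal deformations.

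\begin{thm}\label{thm-iso}
Let $n\ge2$. Then $\HH^{n,m}=0$ for odd $m\ge3$, and
\[
\HH^{n,2g}\cong R^{g-n}_{\FZ}(g)^*,\qquad g\ge2.
\]
A linear form $\varphi$ corresponds to the deformation with $h_v=\int u_2r_\varphi\,dx$.
\end{thm}
\begin{proof}
Every shear invariant has even order, and those of type $(n-1,2g-2)$ are the $r_\varphi$ with $d=g-n\ge0$. By Proposition \ref{prop-res} and the implication (c)$\Rightarrow$(a), the residue embeds $\HH^{n,2g}$ into $R^{g-n}_{\FZ}(g)^*$. If $\varphi$ satisfies (a), the density $F$ constructed above does not involve $u$. It defines a deformation by Proposition \ref{prop-res}, and $h_v$ is given by \eqref{hv}.
\end{proof}

\begin{ex}
Let $g=5$ and $d=2$. Then $r_\varphi=u_2^4\bigl(\frac12\varphi(\kappa_1^2)\ell_1^2-\varphi(\kappa_2)\ell_2\bigr)$. By \eqref{l12} the polar part of $u_2r_\varphi$ is
\[
\Bigl(\frac{25}{1152}\varphi(\kappa_1^2)-\frac5{16}\varphi(\kappa_2)\Bigr)\frac{u_3^4}{u_2}.
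\]
So condition (b) is the known relation $5\kappa_1^2=72\kappa_2$ in $R^2(\M_5)$.
\end{ex}

\begin{rmk}
By \eqref{theta} with $N=n$, the Hamiltonian $h_v$ is given by $\varphi(\pi_*\Theta^g/g!)$. The class $\Theta^g/g!$ is the double ramification cycle \cite{Ha}, so this is an infinitesimal form of Buryak's construction \cite{Bu}. The Faber-Zagier relations are therefore complete in $H^*(\M_g)$ if and only if every deformation of order $2g$ is obtained in this way from a homology class of $\M_g$.
\end{rmk}

\section{Multilocal functionals}

To study deformations of fixed degree and large order we treat all orders at once. Let
\[
\hF^n=\prod_m\F^{n,m},\qquad \hF=\bigoplus_{n\ge1}\hF^n .
\]
An element of $\hF$ behaves like a nonlocal functional whose kernel is a distribution. We will filter $\hF$ by the support of this kernel.

Let $\OO_l$ be the ring of translation invariant polynomials in $x_1,\dots,x_l$. Its dual is the space of \emph{kernels}
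\[
\K_l=\OO_l^*=\C[[\xi_1,\dots,\xi_l]]/(\xi_1+\dots+\xi_l),
\]
where $\xi_iK=K\circ\p/\p x_i$. Put $\Pi_l=\prod_{i<j}(x_i-x_j)$. For $l\ge2$, let $N_l$ be the quotient of $\K_l$ by the kernels that vanish on $\Pi_l^c\OO_l$ for some $c$. Thus an element of $N_l$ is a linear form defined on the polynomials that vanish to a sufficiently high order on the diagonals. For example,
\[
N_2=\C[[\xi]]/\C[\xi],\qquad \xi=\xi_2=-\xi_1 .
\]

Define $I:\OO_l\to\OO_2$ by the integral over a simplex
\[
(I\psi)(x_1,x_l)=\int_{x_1<x_2<\dots<x_{l-1}<x_l}\psi\,dx_2\cdots dx_{l-1}.
\]
For a permutation $\tau$ of the interior indices $2,\dots,l-1$, let $I_\tau$ be the integral over the permuted simplex. Let $N_l^\circ\subset N_l$ be the common kernel of $\xi_2,\dots,\xi_{l-1}$.

\begin{lem}\label{lem-N}
Let $l\ge2$.
\begin{enumerate}
\item[(i)] The Koszul complex of $\xi_1,\dots,\xi_{l-1}$ on $N_l$ is exact. In particular, no nonzero element of $N_l$ is killed by all of these operators.
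\item[(ii)] Every element of $N_l^\circ$ can be written uniquely as $\sum_\tau W_\tau\circ I_\tau$ with $W_\tau\in N_2$. The operator $\xi_l=-\xi_1$ acts on $N_l^\circ$ by $W_\tau\mapsto\xi W_\tau$, and this action is bijective.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Multiplication by $x_i-x_l$ acts on $\K_l=\C[[\xi_1,\dots,\xi_{l-1}]]$ as $\p/\p\xi_i$, and it descends to $N_l$. These operators give a homotopy between zero and an operator that multiplies the homogeneous component of degree $j$ by $j$ plus a constant. The latter is invertible on $N_l$, because polynomial kernels vanish in $N_l$.

(ii) Fix an interior index $k$. For $i\ne1,k$ put $J_i\psi=\int_{x_1}^{x_i}\psi\,dx_k$. We claim that
\[
N_{l-1}^{\oplus(l-2)}\to\ker(\xi_k|_{N_l}),\qquad (K_i)\mapsto\sum_iK_i\circ J_i,
\]
is an isomorphism. It is well defined, since $J_i$ maps $\Pi_l^c\OO_l$ into $\Pi_{l-1}^c\OO_{l-1}$ and kills the $x_k$-derivatives of elements of $\Pi_l\OO_l$.

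Take $\psi=\p\tilde\psi/\p x_k$, where $\tilde\psi$ is a Hermite interpolation polynomial in $x_k$ with nodes $x_i$. This shows that for each $c$ there is a $c'$ such that the image of $\Pi_l^c\OO_l$ under $(J_i)$ contains $(\Pi_{l-1}^{c'}\OO_{l-1})^{\oplus(l-2)}$. So the map is injective.

Next, if $\psi\in\Pi_l^c\OO_l$ and all $J_i\psi$ vanish, then the primitive $\int_{x_1}^{x_k}\psi\,dx_k$ belongs to $\Pi_l^c\OO_l$. Hence for large $c$ an element of $\ker\xi_k$, restricted to $\Pi_l^c\OO_l$, factors through $(J_i)$. So the map is surjective.

This isomorphism commutes with $\xi_j$ for $j\ne k$. Applying it to all interior indices in turn, we identify $N_l^\circ$ with $(l-2)!$ copies of $N_2$ by means of $(l-2)!$ iterated integrals. These integrals are linearly independent, and each of them is a sum of some of the $(l-2)!$ operators $I_\tau$. So the $I_\tau$ can be used in their place.
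\end{proof}

Let $\A_+\subset\A$ consist of the polynomials without constant term. For $K\in\K_l$ and $\rho_1,\dots,\rho_l\in\A_+$ we define
\[
[K;\rho_1,\dots,\rho_l]=\int K(\p^{(1)},\dots,\p^{(l)})\,\rho_1\cdots\rho_l\,dx\in\hF,
\]
where $\p^{(i)}$ acts on the $i$-th factor. Let $\Phi_l$ be the span of such functionals with at most $l$ factors. Then $\Phi_1=\F$ and $\hF^n\subset\Phi_n$. The spaces $\Phi_l$ are preserved by $X_f$, by $\p/\p u$, and by multiplication of the components of different orders by arbitrary constants.

The quotient $\Phi_l/\Phi_{l-1}$ will be described inside the space
\[
\Sy_l=N_l\otimes\A^{\otimes l}.
\]
Denote by $w_i$ the variable $u$ of the $i$-th factor. We treat the elements of $N_l$ as coefficients depending on $x_1,\dots,x_l$, so that the total derivative in the $i$-th factor is $\nabla_i=\p^{(i)}-\xi_i$. Let $E_i$ be the corresponding variational derivative. For $P\in\Sy_l$, let $\mathsf H_iP$ be the difference between the Fr\'echet derivative of $P$ in the $i$-th factor and its adjoint. Finally, we put
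\begin{equation}\label{calX}
\X_f=\sum_{i=1}^l\Bigl(f(w_i)\,\xi_i+\sum_{j\ge1}f^{(j)}(w_i)L_j^{(i)}\Bigr).
\end{equation}
These operators commute with multiplication by $w_i$ and by $\xi_i$.

\begin{lem}\label{lem-symbol}
For $l\ge2$ the \emph{symbol map}
\[
[K;\rho_1,\dots,\rho_l]\mapsto\sum_{\tau\in S_l}\tau\bigl(E_1\cdots E_l(K\otimes\rho_1\otimes\dots\otimes\rho_l)\bigr)
\]
identifies $\Phi_l/\Phi_{l-1}$ with the space of $S_l$-invariant $P\in\Sy_l$ that satisfy $\mathsf H_iP=0$ for all $i$. It takes $X_f$ to $\X_f$ and $\p/\p u$ to $\sum_i\p/\p w_i$.
\end{lem}
\begin{proof}
The map $K\mapsto[K;u,\dots,u]$ identifies $\hF^n$ with the $S_n$-coinvariants of $\K_n$. We say that a kernel is supported on a subvariety $Z$ if it vanishes on a power of the ideal of $Z$. By the Artin-Rees lemma, a kernel supported on $Z\cup Z'$ is the sum of a kernel supported on $Z$ and a kernel supported on $Z'$.

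A partition of $\{1,\dots,n\}$ into blocks $S_1,\dots,S_l$ defines a diagonal. The kernels supported on it are the finite sums of products of a series $K(\xi_{S_1},\dots,\xi_{S_l})$ and a polynomial in $\xi_1,\dots,\xi_n$. Hence $\Phi_l\cap\hF^n$ comes from the kernels supported on the locus $Z_l$ where at most $l$ of the points $x_i$ are distinct. Two different diagonals with $l$ blocks meet inside $Z_{l-1}$, and each of them meets $Z_{l-1}$ in the locus $\Pi_l=0$. So modulo kernels supported on $Z_{l-1}$ we get a direct sum over these diagonals, with $K$ taken in $N_l$. Passing to coinvariants gives
\[
\Phi_l/\Phi_{l-1}\cong\Bigl(N_l\otimes\A_+^{\otimes l}\Big/\sum_i\operatorname{Im}\nabla_i\Bigr)_{S_l}.
\]

The injectivity of $E_1\cdots E_l$ on this quotient and the description of its image are the usual Helmholtz theorem \cite[Sec.\,5.4]{Ol}, applied in each factor. Its proof by the homotopy formula involves only the variables $u_s$, so it is valid for our coefficients. The Fr\'echet derivative of $f(u)u_1$ is $\p\circ f(u)$. Therefore the flow acts on variational derivatives by $X_f-\sum f(w_i)\nabla_i$, which equals $\X_f$ by \eqref{XL}. The statement about $\p/\p u$ is clear.
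\end{proof}

The \emph{order} of an element of $\Sy_l$ will mean its maximal order in $\A^{\otimes l}$. We split $\Sy_l=\Sy_l^0\oplus\Sy_l^+$ into the part $\Sy_l^0=N_l[w_1,\dots,w_l]$ of order zero and the span of the terms of positive order. The operators $\X_f$ preserve this splitting and raise the order by at most one.

\begin{lem}\label{lem-inj}
Let $l\ge2$.
\begin{enumerate}
\item[(i)] The operator $\X_v$ is injective on $\Sy_l$ and on $\Sy_l^+/(w_i-w_j)\Sy_l^+$. It raises the order of a nonzero element of $\Sy_l^+$ by exactly one.
\item[(ii)] If $P\in\Sy_l$ is $S_l$-invariant and $\X_vP$ is a symbol, then $P$ is a symbol.
\item[(iii)] If $G\in\hF$ and $X_vG\in\Phi_l$, then $G\in\Phi_l$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Split $\Sy_l^+$ according to the set of factors that have positive order. Consider one summand, and let $i$ belong to its set. By \eqref{L1}, $L_1^{(i)}$ multiplies each monomial by a positive multiple of $u_1^{(i)}$, up to terms of lower degree in $u_1^{(i)}$. The other terms of $\X_v$ do not raise this degree. This proves the statements about $\Sy_l^+$.

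On $\Sy_l^0$ we have $\X_v=\sum w_i\xi_i$. By McCoy's theorem on zero divisors of polynomial modules, a nonzero kernel would give a nonzero element of $N_l$ killed by all the $\xi_i$. This is excluded by Lemma \ref{lem-N}.

(ii) The operator $\mathsf H_iP$ transforms as a two-form:
\[
\mathsf H_i(\X_vP)=\Bigl(X_v-\sum_jw_j\nabla_j\Bigr)\cdot\mathsf H_iP+\mathsf H_iP\circ\p\circ w_i .
\]
Here $X_v$ and the $\nabla_j$ with $j\neq i$ act on the coefficients, and $\nabla_i$ acts by composition. Suppose that $\mathsf H_iP$ has the leading term $a\,\p^s$. The coefficient of $\p^s$ in this identity gives $\bigl(\X_v+(s+1)u_1^{(i)}\bigr)a=0$. The terms of highest degree in $u_1^{(i)}$ then show that $a=0$.

(iii) Apply (i) to the symbol of $G$ in each $\Sy_{l'}$ with $l'>l$, starting from the largest $l'$.
\end{proof}

\section{Deformations of large order}

Fix $n\ge2$. By a \emph{completed deformation} we mean a linear map $f\mapsto h_f\in\hF$ with $h_1=0$ and $h_v\in\hF^n$ such that
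\begin{equation}\label{completed}
X_fh_\chi=X_\chi h_f,\qquad \frac{\p h_f}{\p u}-h_{f'}=X_fG
\end{equation}
for some $G\in\hF$. Any infinite sum of infinitesimal deformations of types $(n,m)$, one for each $m$, is an example. The conditions \eqref{completed} are preserved when we subtract $X_fF$ with $F\in\hF^{n-1}$.

For $2\le l\le n$, let $\PP_l$ be the space of homogeneous polynomials of degree $n-l$ in $w,w_2,\dots,w_{l-1}$ that are symmetric in $w_2,\dots,w_{l-1}$ and invariant under simultaneous translation of all variables. Its dimension is the number of partitions of $n-l$ into at most $l-2$ parts. This equals the number of partitions of $n-2$ into exactly $l-2$ parts, so
\begin{equation}\label{count}
\sum_{l=2}^n\dim\PP_l=p(n-2).
\end{equation}

\begin{prop}\label{prop-top}
Let $2\le l\le n$. To every completed deformation $h$ with $h_v\in\Phi_l$ one can assign an element $\mathbf a(h)\in N_2\otimes\PP_l$ with the following properties.
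\begin{enumerate}
\item[(i)] It depends linearly on $h$. Multiplying the components of $h$ of order $m$ by arbitrary constants $\lambda_m$ multiplies the coefficient of $\xi^{m+l-2}$ in $\mathbf a(h)$ by $\lambda_m$.
\item[(ii)] If $\mathbf a(h)=0$, then there is an $F\in\hF^{n-1}$ such that $h_f-X_fF\in\Phi_{l-1}$ for all $f$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{completed} and Lemma \ref{lem-inj}(iii), $G$ and all $h_f$ belong to $\Phi_l$. Let $c_f\in\Sy_l$ be the symbol of $h_f$, so that $\X_fc_\chi=\X_\chi c_f$. Put $\Delta=\prod_{i<j}(w_i-w_j)$.

\medskip\noindent\emph{Step 1. There is a unique $P\in\Sy_l[\Delta^{-1}]$ with $c_f=\X_fP$ for all $f$.}

Let $J$ be the order of $c_v$. The equation $\X_vc_f=\X_fc_v$ and Lemma \ref{lem-inj}(i) show that every $c_f$ has order at most $J$. The operators $\X_f$ commute with the $w_i$, so we may extend $\X_f$ and $c_f$ linearly to polynomials $f(v)$ with coefficients in $\C[w_1,\dots,w_l,\Delta^{-1}]$.

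Choose such polynomials $f_i$ with $f_i\equiv\delta_{ij}$ modulo $(v-w_j)^{J+1}$ for all $j$. By \eqref{calX}, $\X_{f_i}$ acts as $\xi_i$ on elements of order at most $J$. Hence $\xi_ic_{f_j}=\xi_jc_{f_i}$. By Lemma \ref{lem-N}(i) there is a unique $P$ with $c_{f_i}=\xi_iP$ for $i<l$. For any $f$ and $i<l$ we then have
\[
\xi_ic_f=\X_{f_i}c_f=\X_fc_{f_i}=\xi_i\X_fP,
\]
so $c_f=\X_fP$. By uniqueness, $P$ is $S_l$-invariant and homogeneous of degree $n-l-1$.

\medskip\noindent\emph{Step 2. The poles of $P$.}

Write $P=P^0+P^+$ according to the splitting of $\Sy_l$. Since $\X_vP^+$ has no poles, Lemma \ref{lem-inj}(i) shows that $P^+$ has none. Taking $f=\prod_{j\ne i}(v-w_j)$ we see that
\[
\prod_{j\neq i}(w_i-w_j)\cdot\xi_iP^0\ \text{ is a polynomial for each } i .
\]
By Lemma \ref{lem-N}(i), all poles of $P^0$ are therefore simple.

Let $W$ be the value of $(w_l-w_1)P^0$ on the hyperplane $w_1=w_l=w$. For an interior index $i$, the function $\xi_iP^0$ has no pole on this hyperplane. So $W$ takes values in $N_l^\circ$. The function $\xi_1\xi_lP^0$ has no poles on the other hyperplanes, so $\xi_1\xi_lW$ is a polynomial. By Lemma \ref{lem-N}(ii), $W$ is itself a polynomial.

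The element $\xi_lW$ is invariant under the permutations that preserve the set $\{1,l\}$. By Lemma \ref{lem-N}(ii) we can therefore write
\[
\xi_lW=\sum_\tau\tau\Bigl(\sum_\alpha(W_\alpha\circ I)\otimes a_\alpha\Bigr),
\]
where $\tau$ runs over the permutations of the interior indices. Here the $W_\alpha\in N_2$ are linearly independent, and the $a_\alpha$ are polynomials of degree $n-l$ in $w,w_2,\dots,w_{l-1}$. The inner sum is invariant under the reversal $i\mapsto l+1-i$. We define
\[
\mathbf a(h)=\sum_\alpha W_\alpha\otimes a_\alpha .
\]
Property (i) is clear from the construction.

The second equation in \eqref{completed} shows that $\sum_i\p P/\p w_i$ is the symbol of $G$. So it has no poles, and the $a_\alpha$ are translation invariant. If $\mathbf a(h)=0$, then by symmetry $P$ has no poles. By Lemma \ref{lem-inj}(ii) it is the symbol of some $F\in\Phi_l$, which proves (ii).

\medskip\noindent\emph{Step 3. The $a_\alpha$ are symmetric in $w_2,\dots,w_{l-1}$.}

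We may assume that $l\ge4$. For $W\in\K_2$ and a polynomial $a(w_1,\dots,w_l)$, define $\langle W;a\rangle\in\Phi_l$ by linearity from
\[
\Bigl\langle W;\prod_i\rho_i'(w_i)\Bigr\rangle=[W\circ I;\rho_1(u),\dots,\rho_l(u)],\qquad\rho_i(0)=0 .
\]
Its symbol is the sum of $\tau((W\circ I)\otimes a)$ over $\tau\in S_l$. We have $X_\chi\rho(u)=\p\int_0^u\chi\rho'\,dv$. Integrating by parts over the simplex, we obtain the exact formula
\begin{equation}\label{boundary}
X_\chi\langle W;a\rangle=\bigl\langle\xi W;(\chi(w_l)-\chi(w_1))a\bigr\rangle+\sum_{i=1}^{l-1}\langle W;b^i_\chi a\rangle .
\end{equation}
The $i$-th term of the sum comes from the face $x_i=x_{i+1}$. It is given by the following polynomial in $l-1$ variables:
\[
b_\chi^ia=\int_0^{w_i}\bigl(\chi(v)-\chi(w_i)\bigr)\bigl(a(\dots,w_{i-1},v,w_i,\dots)-a(\dots,w_{i-1},w_i,v,\dots)\bigr)dv .
\]

Lift the $W_\alpha$ to $\K_2$, substitute $w=(w_1+w_l)/2$ in $a_\alpha$, and put
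\[
e_f=\frac12\sum_\alpha\bigl\langle W_\alpha;\,f[w_1,w_l]\,a_\alpha\bigr\rangle,\qquad f[w_1,w_l]=\frac{f(w_l)-f(w_1)}{w_l-w_1}.
\]
For $K\in N_l^\circ$ we have $\X_f\bigl(K/(w_l-w_1)\bigr)=f[w_1,w_l]\,\xi_lK$. So the symbol of $e_f$ is $\X_fP_1$, where $P_1$ is $S_l$-invariant and has the same residues as $P$. By Lemma \ref{lem-inj}(ii), $P-P_1$ is the symbol of some $F$. Thus
\[
\tilde h_f=h_f-e_f-X_fF\in\Phi_{l-1}.
\]
In $X_\chi e_f-X_fe_\chi$ the first terms of \eqref{boundary} cancel, and \eqref{completed} becomes
\begin{equation}\label{next}
\frac12\sum_{\alpha,i}\Bigl\langle W_\alpha;\ b^i_\chi\bigl(f[w_1,w_l]a_\alpha\bigr)-b^i_f\bigl(\chi[w_1,w_l]a_\alpha\bigr)\Bigr\rangle=X_f\tilde h_\chi-X_\chi\tilde h_f .
\end{equation}

Take the symbols of both sides and project them to $\Sy_{l-1}^0$. Evaluate them at a point with positive real coordinates such that $w_1=w_{l-1}=w$ and no other coordinates coincide. Assume that the largest coordinate is $w_k$, where $1<k<l-1$. If $f$ and $\chi$ vanish at all the $w_i$, the right hand side is zero by \eqref{calX}. The left hand side is a finite combination of fixed elements of $N_{l-1}$, with coefficients that depend continuously on $f$ and $\chi$ in the $C^1$ norm. So it vanishes for all smooth $f,\chi$ that are zero at the $w_i$.

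Let $\chi$ be supported in a small open interval just below $w_k$. Let $f$ be supported in a small neighbourhood of $w$, with $f(w)=0$ and $f'(w)=1$. Every term containing $b_f^i$ then vanishes, since $\chi$ is zero near the support of $f$ and near all the $w_j$. In a term containing $b_\chi^i$, the upper limit of integration must be $w_k$. The divided difference of $f$ in such a term is zero unless its arguments are $w_1$ and $w_{l-1}$, in which case it equals $1$.

Hence only the permutations in $S_{l-1}$ that preserve $\{1,l-1\}$ contribute, and the result lies in $N_{l-1}^\circ$. We take the coefficient of $I$ in the sense of Lemma \ref{lem-N}(ii). It receives equal contributions from the identity and the reversal, and we get
\[
\sum_\alpha W_\alpha\int\chi(v)\bigl(a_\alpha(\dots,w_{k-1},v,w_k,\dots)-a_\alpha(\dots,w_{k-1},w_k,v,\dots)\bigr)dv=0
\]
in $N_2$. The $W_\alpha$ are independent and $\chi$ is arbitrary. So each $a_\alpha$ is symmetric in $w_k$ and $w_{k+1}$ on an open set of real points, and therefore identically. This holds for $2\le k\le l-2$, which shows that $a_\alpha\in\PP_l$.
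\end{proof}

\begin{thm}\label{thm-bound}
For every $n\ge2$ we have $\dim\HH^{n,m}\le p(n-2)$ for all sufficiently large $m$.
\end{thm}
\begin{proof}
Suppose that the inequality fails for an infinite set of orders $m$. For each of them choose $s=p(n-2)+1$ deformations with linearly independent classes. Summing over $m$, we obtain $s$ completed deformations, and they satisfy $h_v\in\Phi_n$.

Suppose we have $s$ completed deformations with $h_v\in\Phi_l$, where $l\ge2$. Suppose also that for each of our orders $m$ their components of order $m$ are independent modulo the maps $f\mapsto X_fF$, $F\in\F$. Choose representatives of the elements $\mathbf a(h)$ in $\C[[\xi]]\otimes\PP_l$. For each $m$ the coefficients of $\xi^{m+l-2}$ are $s$ vectors in $\PP_l$, and we choose $s-\dim\PP_l$ independent linear relations among them.

Using these relations order by order, we get $s-\dim\PP_l$ completed deformations with $\mathbf a=0$, by Proposition \ref{prop-top}(i). By Proposition \ref{prop-top}(ii) we can subtract terms $X_fF$ from them so that they take values in $\Phi_{l-1}$. Their components remain independent in the same sense.

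We carry out this step for $l=n,n-1,\dots,2$. By \eqref{count}, one completed deformation is left at the end. It takes values in $\Phi_1=\F$, so $h_v$ has only finitely many nonzero components. By Lemma \ref{lem-bij} and the equation $X_vh_f=X_fh_v$, the component of $h$ of order $m$ is then zero for all large $m$. This contradicts its independence.
\end{proof}

\section{The tautological ring near its top degree}

Theorems \ref{thm-iso} and \ref{thm-bound} give an upper bound for $\dim R^{g-2-k}(\M_g)$. We now prove the matching lower bound. The only further input is Faber's theorem that $\kappa_{g-2}$ is nonzero in the cohomology of $\M_g$ \cite{Fa}.

For a germ at a nondegenerate critical point let
\[
y=x(\zeta)-x(-\zeta)=2\sum_{j\ge0}c_{2j+1}\zeta^{2j+1}
\]
be the distance between the two points where $u$ takes a given value. The shear invariant
\[
r_0=\res_{\zeta=0}\,y^{2-2g}\,du
\]
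is nonzero and has type $(1,2g-2)$. So $r_0=r_{\varphi_0}$ for a linear form $\varphi_0$ on $\C[\kappa]_{g-2}$. The next lemma is a form of Faber's intersection number formula, see \cite{Fa, GP}. We include a short proof.

\begin{lem}\label{lem-socle}
The spaces $R^{g-2}_{\FZ}(g)$ and $R^{g-2}(\M_g)$ are one-dimensional. The kernel of the map $\C[\kappa]_{g-2}\to H^{2g-4}(\M_g)$ is the kernel of $\varphi_0$.
\end{lem}
\begin{proof}
In a cusp family, let $x_1,x_2,x_3$ be the three values of $x$ over a given $u$. The form
\[
\sum_{i<j}(x_i-x_j)^{2-2g}\,du
\]
is single-valued on a fixed small disc. Its only poles are at the two critical values, with residues $\frac12r_0(\pm b)$. So $r_0(b)+r_0(-b)$ is a contour integral, and it is holomorphic at $b=0$. By Lemma \ref{lem-cusp}, $\varphi_0$ annihilates the Faber-Zagier relations.

A deformation is determined by $h_v$, and $\F^{2,2g}$ is spanned by $\int u_g^2\,dx$. By Theorem \ref{thm-iso}, the dual of $R^{g-2}_{\FZ}(g)$ is therefore spanned by $\varphi_0$. The map from $R^{g-2}_{\FZ}(g)$ to cohomology is nonzero by Faber's theorem, so it is injective.
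\end{proof}

\begin{lem}\label{lem-rank}
For fixed $k$ and all sufficiently large $g$, the pairing $\varphi_0(\alpha\beta)$ between $\C[\kappa]_k$ and $\C[\kappa]_{g-2-k}$ has rank $p(k)$.
\end{lem}
\begin{proof}
We may assume $k\ge1$. Multiply $\Psi$ by $S=1+\sum_{j\ge1}s_jz^j$. Then $\exp(-\sum\ell_j\kappa_j)$ is multiplied by a series $\sum_\mu s^\mu\alpha_\mu$, where $\mu$ runs over partitions and $\alpha_\mu\in\C[\kappa]_{|\mu|}$. By \eqref{Psi}, the same operation replaces $y$ by $y+\sum s_jy_j$, where $y_j$ is the $j$-fold primitive of $y$ with respect to $u$, starting from the critical point.

Take $y$ as the local coordinate and write $u-u_c=U(y)$. Any even polynomial $U$ with $U(0)=0$ and $U''(0)\ne0$ occurs in this way. We have
\[
\nu_j:=\frac{y_j}{y}=\frac1{j!}\int_0^1\bigl(U(y)-U(\theta y)\bigr)^j\,d\theta .
\]
Put $\nu_\mu=\prod_i\nu_{\mu_i}$, and compare the coefficients of $s^\mu$ in $r_0$. We find that the shear invariant attached to the linear form $\beta\mapsto\varphi_0(\alpha_\mu\beta)$ is a nonzero multiple of
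\[
r_\mu=[y^{2g-2}]\ yU'(y)\,\nu_\mu(y).
\]
It suffices to show that the $r_\mu$ with $|\mu|=k$ are linearly independent for large $g$.

The numbers $\nu_1(1),\dots,\nu_k(1)$ are algebraically independent functions of $U$. Indeed, their differentials at $U=y^2$ are proportional to
\[
\int_0^1(1-\theta^2)^{j-1}\bigl(\delta U(1)-\delta U(\theta)\bigr)\,d\theta,\qquad j=1,\dots,k,
\]
and these are linearly independent. So the $\nu_\mu$ are linearly independent functions of $U$ and $y$. We can therefore choose $p(k)$ pairs $(U_a,i_a)$, independent of $g$, such that the matrix $\bigl([y^{2i_a}]\,\nu_\mu(U_a)\bigr)_{a,\mu}$ is invertible.

Now substitute $U=U_a+\epsilon\,y^{2g-2-2i_a}$ in $r_\mu$. As $g\to\infty$, the coefficient of $\epsilon$ is
\[
2g\,[y^{2i_a}]\,\nu_\mu(U_a)+O(1).
\]
The main term comes from the factor $yU'$. The variation of $\nu_\mu$ contributes integrals in which $g$ enters only through the bounded factor $1-\theta^{2g-2-2i_a}$. For large $g$ the matrix of these coefficients is invertible, which proves the independence.
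\end{proof}

\begin{thm}\label{thm-main}
For every $k\ge0$ there is a number $g_0(k)$ such that the following statements hold for all $g\ge g_0(k)$.
\begin{enumerate}
\item[(i)] The group $R^{g-2-k}(\M_g)$ has dimension $p(k)$, and it injects into the cohomology of $\M_g$.
\item[(ii)] The Faber-Zagier relations span all relations of degree $g-2-k$ among the kappa classes.
\item[(iii)] The pairing $R^k(\M_g)\times R^{g-2-k}(\M_g)\to R^{g-2}(\M_g)$ is perfect.
\item[(iv)] The space $\HH^{k+2,2g}$ of infinitesimal deformations of the Riemann hierarchy has dimension $p(k)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $RH^d(\M_g)$ be the image of $R^d(\M_g)$ in cohomology. By Theorem \ref{thm-equiv}, or by \cite{PP}, there are surjections
\[
R^{g-2-k}_{\FZ}(g)\to R^{g-2-k}(\M_g)\to RH^{g-2-k}(\M_g).
\]
For large $g$ the first space has dimension at most $p(k)$, by Theorems \ref{thm-iso} and \ref{thm-bound}. By Lemma \ref{lem-socle}, the pairing of Lemma \ref{lem-rank} factors through $RH^k(\M_g)\times RH^{g-2-k}(\M_g)$. So for large $g$ the last space has dimension at least $p(k)$. Both surjections are therefore isomorphisms, which gives (i), (ii) and (iv). The pairing in (iii) has rank $p(k)$, and $\dim R^k(\M_g)\le\dim\C[\kappa]_k=p(k)$. Hence it is perfect.
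\end{proof}

For example, for all sufficiently large $g$ the groups $R^{g-3}(\M_g)$, $R^{g-4}(\M_g)$ and $R^{g-5}(\M_g)$ have dimensions $1$, $2$ and $3$.

\section{Conclusion}

The infinitesimal tau-symmetric deformations of the Riemann hierarchy are dual to the kappa classes modulo the Faber-Zagier relations. The integrability conditions for these deformations can be solved when the degree is fixed and the order is large. As a result the tautological ring of $\M_g$ stabilizes near its top degree, where it is dual to the stable cohomology. In particular, counterexamples to Faber's perfect pairing conjecture, such as the one in \cite{Pi}, occur at any given distance from the top degree for only finitely many $g$.

Three questions remain open. The first is to find an explicit $g_0(k)$. This requires control of the order of vanishing on the diagonals in Sec.\,4, and it is natural to ask whether a bound linear in $k$ holds. The second is to interpret the obstructions to extending an infinitesimal deformation, which should involve the moduli spaces of curves of compact type. The third is to extend the description by residues to semisimple hierarchies with several components, such as the dispersionless Ablowitz-Ladik hierarchy considered in \cite{Br, LLQZ}.

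\begin{thebibliography}{99}

\bibitem{BD} A. Beilinson, V. Drinfeld, Chiral Algebras, Amer. Math. Soc., Providence, 2004.

\bibitem{Bo} S. Boldsen, Improved homological stability for the mapping class group with integral or twisted coefficients, Math. Z. 270 (2012), 297--329.

\bibitem{Br} A. Brini, The local Gromov-Witten theory of $\mathbb{CP}^1$ and integrable hierarchies, Comm. Math. Phys. 313 (2012), 571--605.

\bibitem{Bu} A. Buryak, Double ramification cycles and integrable hierarchies, Comm. Math. Phys. 336 (2015), 1085--1107.

\bibitem{BR} A. Buryak, P. Rossi, Deformations of the Riemann hierarchy and the geometry of $\overline{\M}_{g,n}$, arXiv:2504.02079.

\bibitem{CFU} C. Chester, B. Friedman, F. Ursell, An extension of the method of steepest descents, Proc. Cambridge Philos. Soc. 53 (1957), 599--611.

\bibitem{CJ} E. Clader, F. Janda, Pixton's double ramification cycle relations, Geom. Topol. 22 (2018), 1069--1108.

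\bibitem{DM} C. Deninger, J. Murre, Motivic decomposition of abelian schemes and the Fourier transform, J. Reine Angew. Math. 422 (1991), 201--219.

\bibitem{Du} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws, II, Comm. Math. Phys. 267 (2006), 117--139.

\bibitem{DLYZ} B. Dubrovin, S.-Q. Liu, D. Yang, Y. Zhang, Hodge integrals and tau-symmetric integrable hierarchies of Hamiltonian evolutionary PDEs, Adv. Math. 293 (2016), 382--435.

\bibitem{DLZ} B. Dubrovin, S.-Q. Liu, Y. Zhang, On Hamiltonian perturbations of hyperbolic systems of conservation laws, I, Comm. Pure Appl. Math. 59 (2006), 559--615.

\bibitem{DZ} B. Dubrovin, Y. Zhang, Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov-Witten invariants, arXiv:math/0108160.

\bibitem{Ey} B. Eynard, Intersection numbers of spectral curves, arXiv:1104.0176.

\bibitem{Fa} C. Faber, A conjectural description of the tautological ring of the moduli space of curves, in: Moduli of Curves and Abelian Varieties, Vieweg, Braunschweig, 1999, 109--129.

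\bibitem{GP} E. Getzler, R. Pandharipande, Virasoro constraints and the Chern classes of the Hodge bundle, Nuclear Phys. B 530 (1998), 701--714.

\bibitem{GZ} S. Grushevsky, D. Zakharov, The double ramification cycle and the theta divisor, Proc. Amer. Math. Soc. 142 (2014), 4053--4064.

\bibitem{Ha} R. Hain, Normal functions and the geometry of moduli spaces of curves, in: Handbook of Moduli, Vol. I, International Press, 2013, 527--578.

\bibitem{HI} F. Hern\'andez Iglesias, A proof of the Hodge universality conjecture at nonzero dispersion, arXiv:2609.11469.

\bibitem{Ja} F. Janda, Frobenius manifolds near the discriminant and relations in the tautological ring, Lett. Math. Phys. 108 (2018), 1649--1675.

\bibitem{LLQZ} S. Li, S.-Q. Liu, H. Qu, Y. Zhang, Tri-Hamiltonian structure of the Ablowitz-Ladik hierarchy, arXiv:2108.03447.

\bibitem{LZ05} S.-Q. Liu, Y. Zhang, Deformations of semisimple bihamiltonian structures of hydrodynamic type, J. Geom. Phys. 54 (2005), 427--453.

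\bibitem{LZ06} S.-Q. Liu, Y. Zhang, On quasi-triviality and integrability of a class of scalar evolutionary PDEs, J. Geom. Phys. 57 (2006), 101--119.

\bibitem{Lo} E. Looijenga, On the tautological ring of $\M_g$, Invent. Math. 121 (1995), 411--419.

\bibitem{MW} I. Madsen, M. Weiss, The stable moduli space of Riemann surfaces: Mumford's conjecture, Ann. of Math. 165 (2007), 843--941.

\bibitem{Ol} P. Olver, Applications of Lie Groups to Differential Equations, 2nd ed., Springer, New York, 1993.

\bibitem{PP} R. Pandharipande, A. Pixton, Relations in the tautological ring of the moduli space of curves, Pure Appl. Math. Q. 17 (2021), 717--771.

\bibitem{PPZ15} R. Pandharipande, A. Pixton, D. Zvonkine, Relations on $\overline{\M}_{g,n}$ via $3$-spin structures, J. Amer. Math. Soc. 28 (2015), 279--309.

\bibitem{PPZ19} R. Pandharipande, A. Pixton, D. Zvonkine, Tautological relations via $r$-spin structures, J. Algebraic Geom. 28 (2019), 439--496.

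\bibitem{Pi} A. Pixton, The tautological ring of $M_{25}$ is not Gorenstein, arXiv:2609.15949.

\bibitem{RW} O. Randal-Williams, Relations among tautological classes revisited, Adv. Math. 231 (2012), 1773--1785.

\bibitem{Yin} Q. Yin, Cycles on curves and Jacobians: a tale of two tautological rings, Algebr. Geom. 3 (2016), 179--210.

\end{thebibliography}

\end{document}
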